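\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Qq}{\mathcal{Q}}
\newcommand{\Rb}{\mathbf{R}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frac}{Frac}

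\begin{document}

\title[Resolution up to \'etale cohomology]{Resolution of arithmetic singularities up to \'etale cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that resolution of singularities in mixed characteristic holds, in all dimensions and at all primes, as far as the purity theorems of \'etale cohomology can tell. Every arithmetic variety has a projective birational model satisfying absolute purity, purity for $\ZZ/p$--coefficients in residue characteristic $p$, and Zariski--Nagata purity. The same holds for all intersections of the components of a boundary divisor. Over a perfect residue field of characteristic $p$ these intersections are close to $F$--rational in the sense of Blickle and Bondu. The main step is a refinement of de Jong's theorem: a Galois alteration can be chosen so that its inertia groups, including the wild ones, are constant along the strata of the boundary.
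\end{abstract}

\maketitle

\section{Introduction}

Let $(A,\mm)$ be a strictly henselian noetherian local ring of dimension $c$ and residue characteristic $p\geq 0$. If $A$ is regular, its \'etale topology obeys three purity theorems.
\begin{enumerate}
\item[(P1)] For $n$ invertible in $A$, the group $H^i_\mm(A,\ZZ/n)$ is isomorphic to $\ZZ/n$ for $i=2c$ and is zero otherwise (Gabber \cite[XVI]{ILO}).
\item[(P2)] If $p>0$ and $c>0$, then $H^i_\mm(A,\ZZ/p)=0$ for $i\leq c$ (\v{C}esnavi\v{c}ius and Scholze \cite[Theorem 1.1.1]{CS}).
\item[(P3)] If $c\geq 2$, the punctured spectrum of $A$ is connected and simply connected (Zariski and Nagata).
\end{enumerate}
We call a noetherian scheme \emph{close to regular} if the strict henselizations at all of its points satisfy (P1), (P2) and (P3).

Throughout, $\Lambda$ is a Dedekind domain of characteristic zero, such as $\ZZ$ or $\ZZ_p$. An \emph{arithmetic variety} is an integral scheme which is flat and projective over $\Lambda$. We prove the following.

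\begin{theorem}\label{thm.main}
Let $X$ be an arithmetic variety and $Z\subsetneq X$ a closed subset. There are a normal arithmetic variety $Y$, a birational morphism $Y\to X$ and distinct prime divisors $D_1,\dots,D_m$ on $Y$ with the following properties.
\begin{enumerate}
\item $Y$ is close to regular. So is every nonempty intersection $D_J=\bigcap_{i\in J}D_i$, and $D_J$ has pure codimension $|J|$.
\item The preimage of $Z$ is a union of some of the $D_i$, and $Y-\bigcup D_i$ is regular. Outside finitely many closed fibers, $Y$ is regular and $\bigcup D_i$ has strict normal crossings.
\item The strict henselization of $Y$ at a point of residue characteristic $p>0$ has a finite extension of $p$--power degree which is a regular local ring.
\end{enumerate}
\end{theorem}

There is no restriction on the dimension or on the residue characteristics, and neither $\Lambda$ nor the function field of $X$ is extended.

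Our terminology is modeled on that of Blickle and Bondu \cite{BB}. They expressed the Lyubeznik numbers of a variety at a point through its \'etale or singular local cohomology. Their hypothesis was that the variety is, away from that point, \emph{close to $F$--rational} (in characteristic $p$) or an intersection cohomology manifold (in characteristic zero). The first condition amounts to (P2), see Section \ref{sec.Frat}, and (P1) is an integral form of the second. Theorem \ref{thm.main} says that singularities of this kind suffice to resolve all others, also in mixed characteristic, where both conditions have to be met at once.

Regular models of arithmetic varieties exist in dimension at most three by Cossart and Piltant \cite{CP}. To our knowledge the problem is open beyond that.\footnote{For varieties over a perfect field, Perry and Schreieder \cite{PS} sketch a proof of resolution when the characteristic is large compared with the dimension. They also report the release of an anonymous Lean proof in arbitrary positive characteristic, which we have not examined. Neither is used here.} In all dimensions there are Cohen--Macaulay models \cite{Kaw,Ces}, which need not satisfy any of (P1)--(P3). There are also the regular alterations of de Jong \cite{dJ96}, whose degree is controlled by Gabber \cite{ILO} and Temkin \cite{TeP}, but these change the function field.

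The results closest to ours concern quotients of Galois alterations. De Jong \cite{dJ97} obtains in this way a birational model $X'/G$ with $X'$ regular. When the action is tame, the quotient singularities can be made toroidal and then resolved. This is due to Abramovich and de Jong \cite{AdJ} in characteristic zero (see also \cite{BP}) and to Gabber \cite[VIII]{ILO} in general. Wild quotients are not covered by these methods, and an isolated fixed point of $\ZZ/p$ already violates (P2) and (P3). We get around this by choosing the alteration more carefully.

\begin{theorem}\label{thm.alt}
Let $X$ and $Z$ be as above. There are a regular arithmetic variety $X'$, a finite group $G$ acting faithfully on $X'$, a $G$--invariant morphism $X'\to X$ and a $G$--stable strict normal crossings divisor $D'\subseteq X'$ such that
\begin{enumerate}
\item $X'/G\to X$ is birational and $D'$ contains the preimage of $Z$;
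\item the fixed locus of every $g\in G$ is, as a set, a union of strata of $(X',D')$.
\end{enumerate}
\end{theorem}

The proof follows de Jong's induction on fibrations by stable curves. The new requirement is that every isolated fixed point in every fiber be a node or a marked point. Marking these points one after another does not visibly terminate, because each new marking enlarges the group and creates new components with fixed points of their own. We avoid this by marking, in a single step, the zeros of a set of \emph{invariant} functions which is closed under differentiation. This is carried out in Section \ref{sec.alt}.

In Section \ref{sec.quot} we construct $Y$ as the quotient of a toroidal blowup of $X'$ and prove (P1). Section \ref{sec.p} treats coefficients in the residue characteristic, by an argument in the spirit of Smith theory. The relation with close to $F$--rational singularities, and the limits of the result, are left to the final section.

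\section{Alterations with constant inertia along strata.}\label{sec.alt}

A \emph{model} of a finitely generated extension of $\Frac\Lambda$ is an arithmetic variety with that function field. The \emph{inertia group} $I_x$ of a point is the stabilizer of a geometric point above it.

\subsection{Fixed points on stable curves}\label{sec.curves}

Let $K_0\subseteq K$ be finitely generated extensions of $\Frac\Lambda$, with $K$ of transcendence degree one over $K_0$. Let $L/K$ be finite Galois. We work in a fixed algebraic closure of $K$ and denote by $C$ the smooth projective curve over $\overline{K}_0$ with function field $L\overline{K}_0$. A finite set $S\subseteq C$ is \emph{invariant} if it is stable under $\Gal(L\overline{K}_0/K)$. Every finite set lies in an invariant one.

Let $S$ be invariant with $|S|\geq3$. A \emph{base} for $S$ is a normal model $B$ of a finite Galois extension $K_1/K_0$ such that
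\begin{itemize}
\item $\Gal(K_1/K_0)$ acts on $B$;
\item $K_1$ contains $L\cap\overline{K}_0$ and the points of $S$ are $K_1$--rational;
\item $(C,S)$ extends to a stable pointed curve $\Cc\to B$.
\end{itemize}
Bases exist because the moduli stack of stable pointed curves is proper \cite[2.24, 4.17]{dJ96}. Since the extension $\Cc$ is unique, the group $G=\Gal(LK_1/K)$ acts compatibly on $\Cc$ and $B$, permuting the marked sections.

\begin{proposition}\label{prop.curve}
Every finite subset of $C$ lies in an invariant set $S$ having a base $B_1$ with the following property. Let $B$ be any base for $S$ which dominates $B_1$, let $b$ be a geometric point of $B$, and let $g\in G$ fix $b$. Then
\begin{enumerate}
\item if $g$ fixes a smooth unmarked point of $\Cc_b$, it is the identity on the component through that point;
\item $g$ does not interchange the two branches at any node of $\Cc_b$.
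\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the choice of $S$.} Fix $t\in K$ transcendental over $K_0$, and let $\delta$ be its degree on $C$. Let $S_0$ be an invariant set with at least three elements which contains the given points and the poles of $t$. Let $B_0$ be a base for $S_0$, with stable curve $\Cc_0$ and group $G_0$.

Cover the smooth locus of $\Cc_0\to B_0$ by finitely many Zariski open sets, each with an \'etale coordinate $z$ over $B_0$. Cover the nodes by finitely many \'etale charts with coordinates $z,w$ satisfying $zw=\varpi$, where $\varpi$ is a function on an \'etale $B_0$--scheme. On the geometric generic fibers of the charts consider the rational functions
\begin{itemize}
\item $d^it/dz^i$ for $1\leq i\leq\delta$, on all charts;
\item $g^*z-z$ for $g\in G_0$, on the smooth charts;
\item $z-w$, on the nodal charts.
\end{itemize}
Let $S_1\subseteq C$ be the union of $S_0$ and the images of their isolated zeros. Choose a nonconstant polynomial $F$ over $K_0$ vanishing at all finite values of $t$ on $S_1$, and put
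\[
 S=\{\text{poles of }t\}\ \cup\bigcup_{0\leq j<\deg F}\{\text{zeros of }F^{(j)}(t)\}.
\]
The functions $F^{(j)}(t)$ lie in $K$. Hence $S$ is invariant, and it contains $S_1$. Let $B_1$ be a base for $S$ dominating $B_0$.

\emph{Step 2: discs and annuli.} Let $B$, $b$ and $g$ be as in the statement. Forgetting the points of $S-S_0$ gives an equivariant contraction $\kappa\colon\Cc\to\Cc_0\times_{B_0}B$. Choose a complete algebraically closed field $\Omega\supseteq\overline{K}_0$ with a rank one valuation whose ring $\Omega^\circ$ dominates $A=\Oo^{sh}_{B,b}$. We may take $b$ to be defined over the residue field $k$ of $\Omega^\circ$. The valuation need not be $g$--invariant.

We use the usual description of semistable reduction \cite{BL}. The $\Omega$--points which reduce to a given smooth point of $\Cc_0$ form an open disc with coordinate $z$. Those which reduce to a node form the annulus $|\varpi|<|z|<1$. A component of $\Cc_b$ contracted to such a point is a projective line, with coordinate the reduction of some $u=(z-a)/r$. The residue disc of a smooth unmarked point of $\Cc_b$ contains no point of $S$. Finally, Weierstrass preparation gives:
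\begin{enumerate}
\item[(W)] A series in $\Omega^\circ[[u]]$ whose reduction is nonzero and vanishes at $0$ has a zero in the open unit disc.
\end{enumerate}

Let $\xi$ be a smooth unmarked point fixed by $g$, and let $\Gamma$ be its component. Suppose first that $\kappa$ does not contract $\Gamma$, and take a smooth chart containing the image of $\xi$. If $g$ were nontrivial on $\Gamma$, then $g^*z-z$ would restrict to a nonzero function on $\Gamma$ vanishing at $\xi$. By (W) the residue disc of $\xi$ would contain a point of $S_1$, which is impossible. To prove (1) we may therefore assume that $\Gamma$ is contracted.

\emph{Step 3: an invariant function which is a power of a local coordinate.} Choose $\alpha\in\Omega$ and $\lambda\in\Omega^*$ such that $\tau=(t-\alpha)/\lambda$ has a nonconstant reduction $\bar\tau\in k(\Gamma)$. Write $\bar\tau=\psi^q$, where $d\psi\neq0$ and $q$ is a power of the characteristic exponent of $k$. Then $q\leq\delta$. On the residue disc of $\xi$ the function $\tau$ has no pole, so it is a power series over $\Omega^\circ$. Its divided derivative $\frac1{q!}d^q\tau/du^q$ reduces to $(d\psi/du)^q$. This derivative is a constant multiple of $d^qt/dz^q$, which has no zero on the disc. By (W), the function $\psi$ is \'etale at $\xi$.

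Next we show that the disc $\Delta=\{v\in\Omega:|v-\alpha|\leq|\lambda|\}$ contains a root of some $F^{(j)}$ with $j<\deg F$. With at most two exceptions, the points of $\Gamma$ correspond to open discs $|u-u_0|<1$ in $C(\Omega)$ which do not meet $S_0$. Since $\Gamma$ has at least three special points, one of these discs contains a point $s\in S$. On that disc $t$ has no pole, so $|\tau(s)|\leq1$. Thus $t(s)$ is a root as required.

Take the largest $j<\deg F$ for which $F^{(j)}$ has a root in $\Delta$. Scale $F^{(j)}(\alpha+\lambda v)$ to a polynomial $H\in\Omega^\circ[v]$ with nonzero reduction $\bar H$. Then $\bar H$ is nonconstant. For $i\geq1$ the polynomial $H^{(i)}/i!\in\Omega^\circ[v]$ is zero or has no root in $\Omega^\circ$, so its reduction is constant. By Taylor's formula, $\bar H(v+\epsilon)-\bar H(v)$ does not depend on $v$. In other words $\bar H-\bar H(0)$ is additive. A nonzero additive polynomial is a Frobenius power of one with nonzero constant derivative. Consequently
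\begin{equation}\label{eq.theta}
 \bar H(\bar\tau)=\vartheta^{q'},
\end{equation}
where $\vartheta\in k(\Gamma)$ is \'etale at $\xi$ and $q'$ is a power of the characteristic exponent. The left side is the reduction of a constant multiple of $\varphi=F^{(j)}(t)$. As $\varphi$ has no zero on the residue disc of $\xi$, (W) gives $\vartheta(\xi)\neq0$.

\emph{Step 4: proof of (1).} Choose a section of $\Cc_A$ through a smooth unmarked point of $\Gamma$, and let $\mu\in(\Frac A)^*$ be the value of $\varphi$ on it. At that point the divisor of $\varphi$ is vertical, hence pulled back from the normal ring $A$. So $\varphi/\mu$ is a unit there, and its restriction to $\Gamma$ is a nonzero constant multiple of \eqref{eq.theta}. Since $\varphi\in K$ is invariant, $g$ multiplies $\varphi/\mu$ by $\mu/g^*\mu$. This element of $\Frac A$ is a unit at the generic point of $\Gamma$, so it is a unit of $A$. Thus $g$ multiplies $\vartheta^{q'}$ by a constant, and evaluation at $\xi$ shows that the constant is $1$. Hence $g$ fixes $\xi$ and the local coordinate $\vartheta$, and so it is the identity on $\Gamma$.

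\emph{Step 5: proof of (2).} Let $g$ fix a node $\nu$. An automorphism of a tree which fixes a vertex reverses no edge. If $\kappa(\nu)$ is a smooth point, this applies to the tree formed by the components contracted to $\kappa(\nu)$ and the component to which they are attached.

Suppose that $\kappa(\nu)$ is a node. A zero of $z-w$ gives a marked section $s$ on the circle $|z|=|w|$. So the chain which replaces $\kappa(\nu)$ has a component $\Gamma$ corresponding to this circle, and $s$ is attached to the chain at $\Gamma$. The coordinates $z,w$ of a node are unique up to units and order \cite[\S2]{FKa}. Since $z/w=1$ along $s$, the function $z/w$ is a unit of $A$ along $g(s)$. Thus $g(s)$ is also attached at $\Gamma$, and $g\Gamma=\Gamma$. Hence $g$ reverses no edge of the tree of components contracted to $\kappa(\nu)$. At the two remaining nodes above $\kappa(\nu)$ exactly one branch is contracted, so the branches are not interchanged there either.
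\end{proof}

\begin{remark}
The set $S$ is chosen before $B$, although $G$ grows with $B$. This is what makes the induction below possible. Closing a set of polynomials under differentiation is borrowed from Thom's lemma in real algebraic geometry. The use of higher derivatives on discs in residue characteristic $p$ goes back to Ax \cite{Ax}; compare also \cite{TeM}.
\end{remark}

\subsection{Toroidal lemmata and proof of Theorem \ref{thm.alt}}

For log regular pairs $(X,D)$ we refer to \cite{KKa}, \cite{Niz} and \cite[VI]{ILO}. Log structures are taken in the \'etale topology. A \emph{monomial} is a function invertible outside $D$. At a geometric point $x$ we write $Q_x$ for the monoid of regular monomials modulo units, and $M_x$ for its group. If $Q_x$ is free, then $X$ is regular and $D$ has normal crossings at $x$. The \emph{strata} are the connected components of the loci on which the rank of $M_x$ is constant. They are regular. The strata of the strict localization at $x$ correspond to the faces of $Q_x$.

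\begin{definition}
Let $(X,D)$ be a log regular arithmetic variety. A faithful action of a finite group $G$ on $(X,D)$ is \emph{stratified} if
\begin{enumerate}
\item[(S1)] $|G|$ is invertible on $X-D$;
\item[(S2)] for every geometric point $x$, the group $I_x$ acts trivially on $Q_x$ and on the closed stratum of the strict localization at $x$.
\end{enumerate}
\end{definition}

By (S2), a fixed locus meets each stratum $O$ in an open and closed subset. So all points of $O$ have the same inertia group $I_O$, and the action on $X-D$ is free. There is a homomorphism
\[
 \rho_x\colon I_x\longrightarrow\Hom(M_x,k(x)^*),\qquad \rho_x(g)(m)=(g^*m/m)(x).
\]
For $H\subseteq I_x$ let $M_x^H$ be the sublattice on which $\rho_x(H)$ is trivial. By (S1), a prime divisor of $|G|$ is a monomial, so on each stratum it vanishes everywhere or nowhere. As $\rho_x(g)(m)$ is a $|G|$th root of unity, the condition $\rho_x(g)(m)=1$ is therefore locally constant along strata.

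We shall use Gabber's theorem on very tame quotients \cite[VI, 3.2]{ILO} in the following form.
\begin{enumerate}
\item[(Q)] Let a finite group $H$ of invertible order act faithfully on a strictly henselian log regular ring $R$, and trivially on its monoid $Q$ and its closed stratum. Then $R^H$ is log regular with monoid $Q\cap M^H$.
\end{enumerate}

\begin{lemma}\label{lem.local}
Let the action be stratified and let $p$ be the characteristic exponent of $x$.
\begin{enumerate}
\item $I_x=P\rtimes T$, where $P=\ker\rho_x$ is a $p$--group and $T$ is abelian of order prime to $p$.
\item Let $O$ be a stratum of the strict localization at $x$, and let $Q'\subseteq Q_x$ be the face of monomials invertible on $O$. Then $\rho_x(I_O)$ consists of the elements of $\rho_x(I_x)$ which are trivial on $Q'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g\in I_x$ have order prime to $p$, with $\rho_x(g)$ trivial on $Q'$. The cotangent space of $\overline O$ at $x$ is an extension of that of the closed stratum by the span of the nonunit monomials in $Q'$. On both pieces $g$ is trivial. Its order is invertible, so it acts trivially on $\overline O$.

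Taking for $O$ the open stratum shows that $\ker\rho_x$ is a $p$--group. The image of $\rho_x$ is abelian of order prime to $p$, so (1) follows from the Schur--Zassenhaus theorem. Applied to elements of $T$, the same observation gives one inclusion in (2). The other is clear, since $I_O$ acts trivially on $\overline O$.
\end{proof}

By a \emph{log blowup} we mean the normalized blowup of a monomial ideal. It is again log regular \cite[\S4]{Niz}.

\begin{lemma}\label{lem.blowup}
Let the action on $(X,D)$ be stratified and let $X_1\to X$ be an equivariant log blowup. Then the action on $X_1$ is stratified. Let $x_1$ lie above $x$, and let $E\subseteq M_x$ be the lattice of monomials invertible at $x_1$. Then $M_{x_1}=M_x/E$,
\[
 I_{x_1}=\{g\in I_x:\rho_x(g)\text{ is trivial on }E\},
\]
and $\rho_{x_1}$ is induced by $\rho_x$.
\end{lemma}

\begin{proof}
Over $R=\Oo^{sh}_{X,x}$, the scheme $X_1$ is covered by the spectra of rings $R\otimes_{\ZZ[Q_x]}\ZZ[Q']$ with $Q_x\subseteq Q'\subseteq M_x$. An element $g\in I_x$ preserves these charts. On the fiber over $x$ it multiplies the coordinate $m\in Q'$ by $\rho_x(g)(m)$. This gives the formulas, and shows that $I_{x_1}$ is trivial on $M_{x_1}$. A stratum of $X_1$ maps into a stratum of $X$, and $E$ is locally constant along it. So the inertia group is constant on it. Strata are reduced, whence (S2). Condition (S1) is unaffected.
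\end{proof}

We call a strict normal crossings divisor \emph{$G$--strict} if distinct components in one orbit are disjoint. Theorem \ref{thm.alt} follows from the next statement by taking for $K$ the function field of $X$.

\begin{theorem}\label{thm.ind}
Let $K$ be finitely generated over $\Frac\Lambda$, let $X$ be a model of a finite extension of $K$, and let $Z\subsetneq X$ be closed. There is a finite Galois extension of $K$, with group $G$, having a regular model $X'$ and a $G$--strict normal crossings divisor $D'$ such that the action on $(X',D')$ is stratified, $X'$ dominates $X$, and $D'$ contains the preimage of $Z$.
\end{theorem}

\begin{proof}
Let $L/K$ be the Galois closure of the function field of $X$. Embed $X$ in $\PP^N_\Lambda$, not inside a coordinate hyperplane, and choose a form $f$ vanishing on $Z$ but not on $X$. Let $\Phi\subseteq L^*$ consist of the $x_i/x_0$ and $f/x_0^{\deg f}$.

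It suffices to find a log regular model of a Galois extension containing $L$, with stratified action, on which the elements of $\Phi$ are monomials. Indeed, the log blowup of the product of the conjugates of the fractional ideal $(x_i/x_0)_i$ then maps to $X$, and the preimage of $Z$ lies in its boundary. Further equivariant log blowups make it regular \cite[VIII, 3.4]{ILO} and make the boundary $G$--strict \cite[7.2]{dJ96}. The action remains stratified by Lemma \ref{lem.blowup}.

We use induction on the transcendence degree of $K$. If it is zero, take the normalization of $\Lambda$ in $L$. As boundary take the ramified points together with the zeros and poles of $|G|$ and of the elements of $\Phi$.

Otherwise choose $K_0\subseteq K$ as in Section \ref{sec.curves}, and apply Proposition \ref{prop.curve} to the zeros and poles of $\Phi$ on $C$. This gives $S$ and $B_1$. Choose a closed subset $Z_1\subsetneq B_1$ outside of which $[L:K]$ is invertible, the stable curve is smooth, and the elements of $\Phi$ are invertible away from the marked sections. The induction hypothesis for $K_0$, $B_1$ and $Z_1$ gives a model $(B,D_B)$ of a Galois extension $K_1/K_0$. It is a base for $S$.

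Let $X'=\Cc$ be the stable curve over $B$, and let $D'$ be the union of the marked sections and the preimage of $D_B$. This pair is log regular \cite[VI, 1.9]{ILO}, and the elements of $\Phi$ are monomials. Condition (S1) holds because $|G|$ divides $[L:K][K_1:K_0]$.

For (S2) let $x$ lie above $b$ and let $g\in I_x$. Then $g$ is trivial on $Q_b$ and on the closed stratum $O$ of the strict localization at $b$. Suppose that $x$ is a marked point or a node. Then $Q_x$ is generated over $Q_b$ by an equation of the section, respectively by the two coordinates of the node. Their classes are fixed by $g$, in the second case by Proposition \ref{prop.curve}\,(2). The closed stratum at $x$ maps isomorphically to $O$, so $g$ is trivial on it.

Suppose finally that $x$ is smooth and unmarked. Then $Q_x=Q_b$, and the closed stratum at $x$ is the strict localization of $\Cc_O$. At every node $zw=\varpi$ of $\Cc_b$ the function $\varpi$ is a nonunit monomial, so it vanishes on $O$. Hence the normalization of $\Cc_O$ is a disjoint union of smooth stable pointed curves over $O$. The one through $x$ is preserved by $g$, which acts on it over $O$. By Proposition \ref{prop.curve}\,(1), $g$ is the identity on its closed fiber. The automorphism scheme of a stable pointed curve is unramified, so $g$ is the identity on the whole curve.
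\end{proof}

\section{The quotient and the case of invertible coefficients.}\label{sec.quot}

Let $X$ and $Z$ be as in Theorem \ref{thm.main}. After blowing up $Z$ we may assume that it is the support of a Cartier divisor. Let $(X',D')$ and $G$ be given by Theorem \ref{thm.ind} for the function field of $X$.

\subsection{Choice of a subdivision}

For a stratum $O$ of $X'$ let $M_O$ be its lattice of monomials, $N_O$ the dual lattice and $\sigma_O$ the positive orthant. The rays of $\sigma_O$ correspond to the components of $D'$ containing $O$. These cones form the cone complex $\Sigma$ of $(X',D')$. Let $N_O^I\supseteq N_O$ be the lattice dual to $M_O^{I_O}$. For $x\in O$, an embedding of the roots of unity of $k(x)$ in $\QQ/\ZZ$ identifies $N_O^I/N_O$ with $\rho_x(I_O)$.

The lattices $N_O^I$ do not fit together, because $p$--power roots of unity are lost in characteristic $p$. We correct this as follows. Call $O$ \emph{special} if a prime $p$ dividing $|G|$ vanishes on it. In that case let $O^h$ be the stratum of the face of $\sigma_O$ spanned by the components on which $p$ does not vanish identically. It is not special. If $O$ is not special, put $O^h=O$. Define
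\[
 N_O^+=N_O^I+N_{O^h}^I .
\]

\begin{lemma}\label{lem.lattice}
If $\sigma_{O'}$ is a face of $\sigma_O$, then $N_O^+\cap\langle\sigma_{O'}\rangle=N_{O'}^+$, where the brackets denote the linear span. If $O$ is special of characteristic $p$, then $N_O^+/N_O^I$ is a $p$--group.
\end{lemma}

\begin{proof}
It is enough to argue after localizing at a prime $\ell$ dividing $|G|$. Suppose that $\ell$ is invertible on $O$. Specialization from $O'$ to a point of $O$ is then injective on $\ell$--power roots of unity, so Lemma \ref{lem.local}\,(2) gives
\begin{equation}\label{eq.face}
 N_O^I\cap\langle\sigma_{O'}\rangle=N^I_{O'}\qquad\text{at }\ell .
\end{equation}
In particular $N^+=N^I$ at $\ell$ for both $O$ and $O'$. This proves both assertions at $\ell$.

If $\ell$ vanishes on $O$, then $N_O^I=N_O$ at $\ell$. So $N_O^+$ is, at $\ell$, the direct sum of $N^I_{O^h}$ and the standard lattice on the remaining rays. The same is true for $O'$. The claim follows from \eqref{eq.face} for $O^h$ and $(O')^h$.
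\end{proof}

Thus $N^+$ is a second $G$--invariant integral structure on $\Sigma$. Since $D'$ is $G$--strict, $\Sigma/G$ is again a cone complex. It has a projective subdivision which is regular for $N^+$, by \cite[II.2, Theorem 11*]{KKMS}. Let $\Sigma_1$ be the induced subdivision of $\Sigma$. Let $\Sigma_2$ be the barycentric subdivision of $\Sigma_1$ with respect to $N^+$, which is regular as well. These subdivisions define equivariant log blowups $X_2\to X_1\to X'$. We set
\[
 Y=X_2/G
\]
and let $D_1,\dots,D_m$ be the distinct images of the boundary components of $X_2$. Then $Y$ is a normal arithmetic variety mapping birationally to $X$.

Fix a geometric point $x$ of $X_2$, with characteristic exponent $p$ and image $y\in Y$. Put $R=\Oo^{sh}_{X_2,x}$ and $I=I_x=P\rtimes T$, so that $\Oo^{sh}_{Y,y}=R^I$.

\begin{lemma}\label{lem.picture}
\begin{enumerate}
\item There is a sublattice $M_x^+\subseteq M_x^I=M_x^T$ of $p$--power index such that $Q_x^+=Q_x\cap M_x^+$ is a free monoid, say of rank $r$. The index is $1$ if $|G|$ is invertible at $x$. For a generization $z$ of $x$, the image of $M_x^+$ in $M_z$ is $M_z^+$.
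\item The $r$ boundary components of $\Spec R$ are $I$--stable and lie over $r$ distinct divisors, which we number $D_1,\dots,D_r$.
\item Suppose that $|G|$ is not invertible at $x$. For a suitable numbering there are $h<r$ and normal subgroups $P_h\subseteq P_{h+1}\subseteq\dots\subseteq P_r=P$ of $P$ as follows. Locally $V(p)=D_{h+1}\cup\dots\cup D_r$. Let $z\in\Spec R$ and $P_z=P\cap I_z$. If $z$ has characteristic zero, then $P_z\subseteq P_h$. Otherwise $P_z=P_i$, where $i$ is the largest index such that $z$ lies over $D_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma\in\Sigma_2$ be the cone of $x$ and let $O$ be the stratum of its image in $X'$. By Lemma \ref{lem.blowup}, the dual of $M_x^I$ is $N_O^I\cap\langle\sigma\rangle$. Let $M_x^+$ be the dual of $N_O^+\cap\langle\sigma\rangle$. Then (1) follows from Lemma \ref{lem.lattice} and the regularity of $\Sigma_2$.

The rays of $\sigma$ are the barycenters of a flag $\sigma_1\subsetneq\dots\subsetneq\sigma_r$ in $\Sigma_1$. These cones have different dimensions, so the rays lie in different orbits. Together with (S2) this gives (2).

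For (3) use the numbering of the flag. The monomial $p$ is a nonnegative linear function on $\sigma_r$, so the barycenters on which this function is zero form an initial segment $1,\dots,h$. Let $z$ have characteristic $p$, with $i$ as in the statement. Then $z$ maps to the stratum of $\sigma_i$ in $X_1$. By Lemmata \ref{lem.local} and \ref{lem.blowup}, $P_z$ is the Sylow $p$--subgroup of the inertia group of that stratum. It depends only on $i$, and we call it $P_i$. Let $P_h$ be the group $P_z$ at the generic point of the intersection of the first $h$ components. The asserted inclusions hold because inertia groups are constant on strata and grow under specialization. The subgroups are normal because $P$ preserves every stratum of $\Spec R$.
\end{proof}

\subsection{Parts (2) and (3) of Theorem \ref{thm.main}, and property (P1)}

Suppose that $|G|$ is invertible at $y$. By (Q) and Lemma \ref{lem.picture}, $Y$ is regular at $y$ and $\bigcup D_i$ has strict normal crossings there. By (S1) this covers all points outside $\bigcup D_i$. The preimage of $Z$ has pure codimension one and lies in $\bigcup D_i$. This proves part (2). From now on we assume that $y$ has characteristic $p$ dividing $|G|$. We write $D_J$, for $J\subseteq\{1,\dots,r\}$, also for the corresponding closed subset of $\Spec R^I$, with $D_\emptyset=\Spec R^I$.

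We need two standard facts. First, let $A$ be a log regular local ring with chart $Q\to A$, where $Q$ is sharp. Let $Q\subseteq Q'$ be a Kummer extension of sharp fine saturated monoids, of any index. Then $A\otimes_{\ZZ[Q]}\ZZ[Q']$ is finite, local and log regular, because it has the same dimension and the same closed stratum as $A$. Its degree is the index of the lattices.

Second, let $\pi\colon W\to V$ be a finite surjection of normal integral schemes of generic characteristic zero, of degree prime to $n$. Then $\ZZ/n$ is a direct summand of $\pi_*\ZZ/n$, by the transfer in a Galois closure. This remains true after restriction to a closed subset of $V$.

By (Q), the ring $R^T$ is log regular with monoid $Q_x\cap M_x^T$. For some $a$ this monoid lies in the free monoid $p^{-a}Q_x^+$. The corresponding Kummer extension $R_0$ of $R^T$ is regular and has $p$--power degree over $R^I$. This proves part (3).

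The preimages of $D_1,\dots,D_r$ in $\Spec R_0$ are, as sets, cut out by part of a regular system of parameters. So $D_J$ is the image of a regular local scheme $W_J$ under a finite map $\pi$. In particular it is irreducible of codimension $|J|$. Since $y$ is arbitrary, the global schemes $D_J$ are geometrically unibranch.

\begin{proposition}\label{prop.P1}
Each $D_J$ satisfies \textup{(P1)} at $y$.
\end{proposition}

\begin{proof}
Let $n$ be prime to $p$ and $e=\dim D_J$. Let $\Kk$ be Gabber's dualizing complex of $\ZZ/n$--modules on the excellent scheme $D_J$, normalized by $\Rb\Gamma_y\Kk\cong\ZZ/n$; see \cite[XVII, 0.2]{ILO}. Let $j\colon U\to D_J$ be a dense regular open subset. By absolute purity, both $j^*\Kk$ and $\pi^!\Kk$ are isomorphic to $\ZZ/n(e)[2e]$.

The sheaf $\ZZ/n$ is a summand of $\pi_*\ZZ/n$. Dually, $\Kk(-e)[-2e]$ is a summand of $\pi_*\ZZ/n$, and in particular it is a sheaf. As $W_J$ is normal, $\pi_*\ZZ/n=j_*j^*\pi_*\ZZ/n$, and summands inherit this property. Our two summands are isomorphic on $U$, hence they are isomorphic. Therefore $\Rb\Gamma_y(\ZZ/n(e))\cong\ZZ/n[-2e]$.
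\end{proof}

\section{The case of the residue characteristic.}\label{sec.p}

With $\ZZ/p$--coefficients the transfer from $R_0$ is useless. Instead we compare $\ZZ/p$ with its direct image from a regular cover, and show that the cokernel is built from the very sheaves whose depth we want to bound.

\subsection{A criterion for (P2)}

Let $\pi\colon W\to V$ be a finite surjection of strictly local noetherian schemes, with $W$ regular. Let $v$ be the closed point of $V$. Let $V_1,\dots,V_r\subseteq V$ be closed subsets whose preimages are cut out, as sets, by part of a regular system of parameters, and put $V_J=\bigcap_{i\in J}V_i$. Let $\Aa$ be the smallest class of complexes of $\ZZ/p$--sheaves on $V$ which is closed under extensions and contains $0$ and all
\[
 (\ZZ/p)_{V_J}[-k],\qquad J\subseteq\{1,\dots,r\},\quad k\geq|J| .
\]

\begin{lemma}\label{lem.depth}
Suppose that $\Qq=(\pi_*\ZZ/p)/(\ZZ/p)$ lies in $\Aa$. Then $H^i_v(V_J,\ZZ/p)=0$ for $i\leq\dim V_J$, whenever $\dim V_J>0$.
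\end{lemma}

\begin{proof}
We use descending induction on $J$ and, for fixed $J$, ascending induction on $i\leq e=\dim V_J$. Restricting a generator $(\ZZ/p)_{V_{J'}}[-k]$ of $\Aa$ to $V_J$ and applying $H^{i-1}_v$ gives the group
\[
 H_v^{i-1-k}(V_{J\cup J'},\ZZ/p).
\]
If $J'\subseteq J$, it vanishes by the induction on $i$. Otherwise $i-1-k<e-|J'|\leq\dim V_{J\cup J'}$. The group then vanishes by the induction on $J$, or for degree reasons if that dimension is zero. Hence $H_v^{i-1}(V_J,\Qq)=0$. So $H^i_v(V_J,\ZZ/p)$ injects into the $i$th local cohomology of the reduced preimage of $V_J$. This preimage is regular of dimension $e>0$, and its local cohomology vanishes in degree $i$ by \cite[Theorem 1.1.1]{CS}.
\end{proof}

Call a sheaf \emph{unipotent} if it is a finite iterated extension of the constant sheaf $\ZZ/p$. On a connected scheme these are the local systems whose monodromy is a $p$--group. For disjoint $J$ and $J'$, let $j$ be the inclusion of $V_J-\bigcup_{i\in J'}V_i$ in $V$. The resolution
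\[
 0\to j_!\ZZ/p\to(\ZZ/p)_{V_J}\to\bigoplus_{i\in J'}(\ZZ/p)_{V_{J\cup\{i\}}}\to\cdots
\]
shows that
\begin{equation}\label{eq.inA}
 j_!\Ll[-k]\in\Aa\qquad\text{for $\Ll$ unipotent and }k\geq|J| .
\end{equation}

\subsection{Two Kummer covers}

We return to the ring $R$ and drop the index $x$. Write $[M:M^+]=n_0p^a$ with $p\nmid n_0$, and put $n=(p-1)n_0$. Consider the lattices
\[
 M\ \subseteq\ M_1=M+\tfrac1nM^+\ \subseteq\ M_2=\tfrac1{np^a}M^+ .
\]
After the choice of a chart they define Kummer extensions $R\subseteq R_1\subseteq R_2$. The first is Galois of degree prime to $p$. The second has $p$--power degree, and $R_2$ is regular.

For $g\in P$ the map $m\mapsto g^*m/m$ is a homomorphism $M\to1+\mm_R$. The target is uniquely $n$--divisible, so the map extends uniquely to $M_1$. In this way $P$ acts on $R_1$, commuting with $\Gal(R_1/R)$. Put
\[
 V=\Spec R_1^P,\qquad W=\Spec R_2,
\]
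and let $V_i\subseteq V$ be the reduced preimage of $D_i$. This is a situation as in Lemma \ref{lem.depth}.

\begin{lemma}\label{lem.cover}
\begin{enumerate}
\item The inertia group in $P$ of a point of $\Spec R_1$ equals the group $P_z$ of its image $z\in\Spec R$.
\item $R_1^P$ contains a primitive $p$th root of unity.
\item $U=V[1/p]$ is regular, and $V_1,\dots,V_h$ cut out a strict normal crossings divisor on it.
\end{enumerate}
\end{lemma}

\begin{proof}
The inertia group in $P\times\Gal(R_1/R)$ maps onto $P_z$. It is a product, because the two factors have coprime orders. This gives (1).

Let $m\in M$ be the class of $p$. The element $m/(p-1)$ lands in $M_1$ after multiplication by $p-1$ and after multiplication by $p^a$, so it lies in $M_1$. Since $R_1$ is strictly henselian, it contains a $(p-1)$st root of $-p$, and hence a primitive $p$th root of unity. The $p$--group $P$ fixes the latter, which gives (2).

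For (3) let $z$ have characteristic zero and let $M_{1,z}$ be the lattice of monomials at a point of $\Spec R_1$ above $z$. By (1), the inertia groups in $P$ are constant along strata, so (Q) applies to $P_z$. We compute the invariant sublattice of $M_{1,z}$. After inverting $p$ it is all of $M_{1,z}$, which then equals $\frac1nM_z^+$. After localizing at $p$ we have $M_{1,z}=M_z$. Since $P_z$ is a Sylow $p$--subgroup of $I_z$, the invariant sublattice is then $M_z^{I_z}=M_z^+$. So the invariant sublattice is $\frac1nM_z^+$, and the monoid of $V$ at this point is free. Its rays belong to distinct $V_i$.
\end{proof}

\begin{lemma}\label{lem.filt}
For $\pi\colon W\to V$ the sheaf $\Qq$ lies in $\Aa$.
\end{lemma}

\begin{proof}
For $h\leq i\leq r$ let $\Ff_i$ be the direct image of $\ZZ/p$ under $\Spec R_1^{P_i}\to V$. Then
\[
 \ZZ/p=\Ff_r\subseteq\Ff_{r-1}\subseteq\dots\subseteq\Ff_h\subseteq\pi_*\ZZ/p ,
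\]
and we show that the successive quotients lie in $\Aa$. We use Lemma \ref{lem.picture}\,(3) and Lemma \ref{lem.cover}\,(1) throughout.

Let $i>h$. Over $V_i\cup\dots\cup V_r$ the inertia groups contain $P_i$, so $\Ff_{i-1}=\Ff_i$ there. Over the complement they are contained in $P_{i-1}$, so $\Spec R_1^{P_{i-1}}$ is a torsor under the $p$--group $P/P_{i-1}$. Thus $\Ff_{i-1}/\Ff_i$ is the extension by zero of a unipotent sheaf on this complement, and \eqref{eq.inA} applies.

It remains to treat $(\pi_*\ZZ/p)/\Ff_h$. In characteristic $p$ the map $W\to\Spec R_1$ is radicial and the inertia groups contain $P_h$. So this sheaf is the extension by zero of a sheaf $\Gg$ on $U$. For $J\subseteq\{1,\dots,h\}$ let $\iota_J\colon U_J\to U$ be the inclusion of the stratum which is open in $V_J\cap U$. The sheaf $\Gg$ is an iterated extension of the complexes $\Rb\iota_{J*}\Rb\iota_J^!\Gg$. We claim:
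\begin{enumerate}
\item[($*$)] The cohomology sheaves of $\Rb\iota_J^!\Gg$ are unipotent, and they vanish in degrees below $|J|$ and in large degrees.
\end{enumerate}

Over any stratum of $U$, the reduced cover induced by $W$ is a torsor under a quotient of $P$, followed by a torsor under a diagonalizable $p$--group. By Lemma \ref{lem.cover}\,(2) its monodromy is a $p$--group. Hence $\Gg$ is unipotent on each stratum. It therefore lies in the triangulated category generated by the sheaves $(\ZZ/p)_{V_{J'}\cap U}$. By absolute purity on $U$, where Tate twists are trivial, $\Rb\iota_J^!$ takes each of these to zero or to a shift of $\ZZ/p$. This proves unipotence and boundedness.

The lower bound in ($*$) can now be checked at the generic point of $U_J$, and it is trivial for $J=\emptyset$. On $U$, both $\pi_*\ZZ/p$ and $\Ff_h$ are finite direct images from regular schemes, because $\Spec R_1^{P_h}$ is \'etale over $U$. Their local cohomology at that point is concentrated in degree $2|J|$. So that of $\Gg$ lies in degrees at least $2|J|-1\geq|J|$. This proves ($*$).

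Thus $\Gg$ is an iterated extension of complexes $\Rb\iota_{J*}\ZZ/p\,[-k]$ with $k\geq|J|$. By purity for a strict normal crossings divisor,
\[
 R^q\iota_{J*}\ZZ/p\ \cong\bigoplus_{\substack{J\subseteq J'\subseteq\{1,\dots,h\}\\ |J'|=|J|+q}}(\ZZ/p)_{V_{J'}\cap U}.
\]
Each summand occurs in degree $k+q\geq|J'|$, and $V_{J'}\cap U=V_{J'}-\bigcup_{i>h}V_i$. By \eqref{eq.inA}, the extension by zero of $\Gg$ lies in $\Aa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
After Section \ref{sec.quot}, it remains to check (P2) and (P3) for $D_J$ at a point $y$ whose characteristic $p$ divides $|G|$. By Lemmata \ref{lem.depth} and \ref{lem.filt}, $V_J$ satisfies (P2) at its closed point. The map $V\to\Spec R^I$ has degree $|T|\cdot[M_1:M]$, which is prime to $p$. So $H^i_y(D_J,\ZZ/p)$ is a direct summand of $H^i_v(V_J,\ZZ/p)$, and (P2) follows.

Let $\dim D_J\geq2$ and put $D_J^\circ=D_J-\{y\}$. This scheme is irreducible and geometrically unibranch. By Zariski--Nagata purity, a connected Galois \'etale cover of $D_J^\circ$ splits over the reduced preimage of $D_J^\circ$ in $W$. The function field of that preimage arises from that of $D_J$ by a normal extension whose group is a quotient of the solvable group $I$, followed by a radical extension. Hence the group of the cover is solvable. On the other hand, (P1) and (P2) give
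\[
 H^1(D_J^\circ,\ZZ/\ell)=H^2_y(D_J,\ZZ/\ell)=0
\]
for every prime $\ell$. So the group is trivial, which proves (P3).
\end{proof}

\section{Comparison with close to $F$--rational singularities.}\label{sec.Frat}

A local ring $(A,\mm)$ of characteristic $p$ is close to $F$--rational if $H^*_\mm(A)$, modulo the elements killed by a power of Frobenius, is a simple $A[F]$--module \cite[Definition 4.1]{BB}. Such rings are now often called $F$--nilpotent. The following translation is essentially known, see \cite{BBLSZ} and \cite[\S2]{DW}.

\begin{proposition}\label{prop.Frat}
An integral variety $V$ over a perfect field of characteristic $p$ is close to $F$--rational if and only if all its strict henselizations satisfy \textup{(P2)}.
\end{proposition}

\begin{proof}
Let $d=\dim V$ and embed $V$ locally in a smooth variety $X$ of dimension $n$. By \cite[Proposition 4.2]{BB}, $V$ is close to $F$--rational if and only if $\Rb\Gamma_{[V]}(\Oo_X)[n-d]$ is the intersection homology module $\Ll(V,X)$. Under the Emerton--Kisin correspondence \cite{EK}, as recalled in \cite[\S3]{BB}, this says that $(\ZZ/p)_V[d]$ is perverse for Gabber's $t$--structure \cite{Gab} and is the intermediate extension from the smooth locus. That is a condition at each nongeneric point. If the point has codimension $c$, the stalk must lie in degrees below $c-d$ and the local cohomology in degrees above $c-d$. The first requirement is automatic and the second is (P2).
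\end{proof}

\begin{corollary}\label{cor.Frat}
Suppose in Theorem \ref{thm.main} that the residue fields of $\Lambda$ are perfect. Then every connected component of a $D_J$ which lies in characteristic $p$ is close to $F$--rational. In particular, every integral projective variety over a perfect field $k$ of characteristic $p$ is the image of a close to $F$--rational projective variety under a birational morphism.
\end{corollary}

\begin{proof}
The components are irreducible, so the first statement follows from Proposition \ref{prop.Frat}. For the second let $V\subseteq\PP^N_k$ and let $\Lambda$ be the ring of Witt vectors of $k$. The local ring of $\PP^N_\Lambda$ at the generic point of $V$ has a regular system of parameters $p,f_1,\dots,f_s$. Let $X\subseteq\PP^N_\Lambda$ be the closure of the subscheme defined by the $f_i$. Then $V$ is a divisor on $X$, and $X$ is regular at its generic point. Apply Theorem \ref{thm.main} with $Z=V$. The strict transform of $V$ is one of the $D_i$.
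\end{proof}

The last statement would of course also follow from resolution in characteristic $p$, as reported in \cite{PS}. Theorem \ref{thm.main} concerns the total space in mixed characteristic.

\begin{remark}
Theorem \ref{thm.main} does not produce regular models. Properties (P1)--(P3) are invariant under universal homeomorphisms, so in characteristic $p$ every hypersurface $z^p=f(x_1,\dots,x_d)$ is close to regular. The theorem is better viewed as a cohomological counterpart, in mixed characteristic, of resolution by purely inseparable alterations. The latter was proposed in \cite[2.9]{AO} and proved locally by Temkin \cite{TeI}. What our proof leaves uncontrolled is the scheme structure of the fixed loci. For a group of prime order acting on a regular scheme, the quotient is regular when the fixed \emph{scheme} is a Cartier divisor \cite{KL}.
\end{remark}

\begin{remark}
As usual with de Jong's method, $Y\to X$ need not be an isomorphism over the regular locus of $X$. In particular, a smooth generic fiber may be replaced by another smooth birational model. We do not know whether this can be avoided.
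\end{remark}

\end{document}
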